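\documentclass[oneside,a4paper,10pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[left=2cm,right=2cm,top=3cm,bottom=3cm]{geometry}
\newcommand{\cok}{\operatorname{cok}}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\Sur}{\operatorname{Sur}}
\newcommand{\Fit}{\operatorname{Fit}}
\newcommand{\GL}{\operatorname{GL}}
\newcommand{\M}{\operatorname{M}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fq}{\mathfrak{q}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\calG}{\mathcal{G}}
\newcommand{\calL}{\mathcal{L}}
\theoremstyle{definition}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{problem}[theorem]{Problem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}
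\newtheorem{definition}[theorem]{Definition}

\title{\large\textbf{JOINT DISTRIBUTION OF THE COKERNELS OF RANDOM INTEGRAL MATRICES\\ AT ALL SHIFTS AND ALL PRIMES}}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $A_n$ be a random $n\times n$ integral matrix with independent, bounded and balanced entries, such as a uniform $0/1$ matrix. We prove universality results which involve infinitely many shifts of $A_n$ and all primes at once. The higher Fitting ideals of $A_n-tI_n$ in $\Z[t]$ converge in total variation. The algebra $\Q[t]/(\det(tI_n-A_n))$ has a maximal order of squarefree discriminant with a universal limiting probability, which exceeds $0.18$. For a random linear family with $d$ parameters, the probability that every cokernel in the family has fewer than $r$ generators converges to an explicit Euler product, which is positive exactly when $r^2\ge d+2$. The main tool is a geometric sieve for linear systems with bounded random coefficients, which we prove by the polynomial method.
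\end{abstract}

\section{Introduction}

The cokernel of a Haar random matrix $A_n\in\M_n(\Z_p)$ converges to the Cohen--Lenstra distribution by a theorem of Friedman and Washington \cite{FW89}. Wood \cite{Woo19} extended this to matrices with independent entries that are not concentrated modulo $p$. Much recent work concerns several cokernels attached to the same matrix \cite{CH21,Lee23}. Jung and Lee \cite{JL23} proved, in the Haar case, that the joint distribution of finitely many cokernels $\cok(A_n+x_iI_n)$ converges, and they studied the relations between these groups. Cheong and Yu obtained universality by regarding such cokernels as quotients of a single module over $\Z_p[t]$.

\begin{theorem}
(\cite[Theorem 1.3]{CY23}) Let $P\in\Z_p[t]$ be monic and non-constant, and let $G$ be a finite $\Z_p[t]/(P)$-module. Suppose that the entries of $A_n\in\M_n(\Z_p)$ are independent and take each value modulo $p$ with probability at most $1-\varepsilon$. Then $\PP(\cok(P(A_n))\cong G)$ converges to an explicit limit which depends only on $P$ and $G$.
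\end{theorem}

This is a local result: it involves only finitely many maximal ideals of $\Z[t]$. So do the later universality theorems in \cite{Lvo26,She26}. For an integral matrix one would like to treat all primes together. Nguyen and Wood achieved this for a single cokernel.

\begin{definition}
Fix $0<\varepsilon<1$ and an integer $B\ge1$. A random integer $a$ is \textit{admissible} if $|a|\le B$ and $\PP(a\equiv b \bmod p)\le1-\varepsilon$ for every prime $p$ and every $b$. A random matrix is \textit{admissible} if its entries are independent and admissible.
\end{definition}

For a prime power $q$, put $c_j(q):=\prod_{i=1}^j(1-q^{-i})$ for $0\le j\le\infty$, and
$$
\beta_r(q):=\sum_{j=0}^{r-1}q^{-j^2}\frac{c_\infty(q)}{c_j(q)^2}.
$$
This is the limiting probability that a uniform square matrix over $\F_q$ has corank less than $r$.

\begin{theorem}\label{NW}
(\cite{NW22}) If $A_n\in\M_n(\Z)$ is admissible with identically distributed entries, then the probability that $\cok(A_n)$ is cyclic converges to $\prod_p\beta_2(p)$.
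\end{theorem}

These two theorems lead to the following problem.

\begin{problem}
Determine the joint behavior of the cokernels of all shifts of an admissible matrix, at all primes simultaneously.
\end{problem}

Our first result concerns shifts which depend on any number of parameters. Matrices of corank at least $r$ have codimension $r^2$, and $\operatorname{Spec}\Z[y_1,\dots,y_d]$ has dimension $d+1$. We show that comparing these two numbers gives the exact threshold. Write $r_p(G):=\dim_{\F_p}G/pG$.

\begin{theorem}\label{thmA}
Let $d\ge0$ and $r\ge1$ be integers.
\begin{enumerate}
\item Suppose that $r^2\ge d+2$. Let $A_n$ be admissible, and let $Z_n\in\M_n(\Z[y_1,\dots,y_d])$ be any matrix whose entries have degree at most $B$ and coefficients in $[-B,B]$. There are $C,c>0$, depending only on $\varepsilon,B,d,r$, such that for every $N\ge1$,
$$
\PP\big(r_p(\cok(A_n+Z_n(x)))\ge r\text{ for some }p>N\text{ and some }x\in\Z^d\big)\le \frac CN+Ce^{-n^c}.
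$$
\item Let $A_n^{(0)},\dots,A_n^{(d)}$ be independent admissible matrices. Then
$$
\lim_{n\to\infty}\PP\begin{pmatrix}\cok(A_n^{(0)}+x_1A_n^{(1)}+\dots+x_dA_n^{(d)})\text{ is generated by}\\ \text{fewer than }r\text{ elements for every }x\in\Z^d\end{pmatrix}=\prod_p\beta_r(p)^{p^d}.
$$
The limit is positive if and only if $r^2\ge d+2$.
\end{enumerate}
\end{theorem}

Theorem \ref{NW} is the case $(d,r)=(0,2)$. For scalar shifts we can control the whole Jordan form. Call a prime $p$ \textit{exceptional} for $A\in\M_n(\Z)$ if, over $\overline{\F}_p$, the matrix $A$ has an eigenspace of dimension at least $2$ or has fewer than $n-1$ distinct eigenvalues.

\begin{theorem}\label{thmB}
Let $A_n$ be admissible. There are $C,c>0$, depending only on $\varepsilon$ and $B$, such that the following hold for every $N\ge1$.
\begin{enumerate}
\item The probability that $A_n$ has an exceptional prime $p>N$ is at most $C/N+Ce^{-n^c}$.
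\item For a fixed prime $p$, the probability that $A_n$ has a repeated eigenvalue $\lambda\in\overline{\F}_p$ with $|\F_p(\lambda)|>N$ is at most $C/N+o(1)$.
\end{enumerate}
\end{theorem}

This leads to a global limit law. For $i\ge1$, let $J_i(A)\subset\Z[t]$ be the ideal generated by the minors of order $n-i$ of $A-tI_n$, with $J_i(A)=\Z[t]$ for $i\ge n$. These ideals determine all invariant factors of $A+xI_n$ except the last one, for every $x\in\Z$. If the characteristic polynomial $\chi_A$ is separable, then $K_A:=\Q[t]/(\chi_A)$ is a product of number fields. Let $\Delta(A)$ be the product of their discriminants, and let $\Delta^*(A)$ be the product of the prime powers $p^v\,\|\,\Delta(A)$ with $v\ge2$. Both are defined to be $0$ if $\chi_A$ is not separable.

\begin{theorem}\label{thmC}
Let $A_n$ be admissible for each $n$. Then the pair $\big((J_i(A_n))_{i\ge1},\,\Delta^*(A_n)\big)$ converges in total variation, and the limit does not depend on the distributions of the entries. Moreover:
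\begin{enumerate}
\item $\displaystyle\lim_{n\to\infty}\PP(\cok(A_n+xI_n)\text{ is cyclic for every }x\in\Z)=\prod_p\beta_2(p)^p$.
\item $\displaystyle\lim_{n\to\infty}\PP(A_n\text{ has a cyclic vector modulo every prime})=\zeta(5)^{-1}\prod_{i\ge3}\zeta(i)^{-1}$.
\item $\displaystyle\lim_{n\to\infty}\PP(\Delta(A_n)\text{ is squarefree})=\prod_p\sigma_p$, where the local densities $\sigma_p$ are defined in Section \ref{Sec6}, and
$$
\prod_p\sigma_p\ \ge\ c_\infty(2)\prod_{p>2}c_\infty(p)\Big(1+\frac p{p^2-1}\Big)>0.18.
$$
\end{enumerate}
\end{theorem}

\begin{remark}
\begin{enumerate}
\item If $K_A$ is a field of squarefree discriminant, then its normal closure is an extension of a quadratic field with alternating Galois group, unramified at all finite primes \cite{Kon95}. Eberhard \cite{Ebe22} proved that $K_{A_n}$ is a field with probability tending to $1$ when the entries are uniform in $\{1,\dots,210\}$. So this model gives such an extension with limiting probability greater than $0.18$.
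\item Lvov and Van Werde \cite{LVW26} conjecture Euler products for the squarefreeness of the discriminant of $\chi_A$ when $A$ is symmetric. They point out the difficulty caused by the infinitely many maximal ideals of $\Z[t]$. We do not prove their conjecture. Our matrices are not symmetric, and $\Delta(A)$ differs from the discriminant of $\chi_A$ by the square of an index whose large prime factors we do not control.
\end{enumerate}
\end{remark}

For matrices of fixed size with large entries, large primes are removed by the geometric sieve of Ekedahl \cite{Eke91} (see also \cite{Poo03}). That sieve needs a variable with a long range, and it gives nothing for $0/1$ entries. Nguyen and Wood \cite{NW22,NW25} instead keep a short list of dangerous primes and eliminate them with a fresh random vector. Xiang \cite{Xia26} uses a related argument for maximal ideals of $\Z[t]$ in his work on generalized spectra of graphs. Such arguments use one equation for each independent row or column. They therefore see only about $2r$ of the $r^2$ equations in Theorem \ref{thmA}. They also do not separate the equations $\chi(\lambda)=\chi'(\lambda)=\chi(\mu)=\chi'(\mu)=0$, which are all imposed by the same row.

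Section \ref{Sec3} contains a sieve which allows all the equations to involve the same variables (Theorem \ref{sieve}). Its proof is an arithmetic form of the degree reduction argument of Guth and Katz \cite{GK10}. To apply it, we show in Section \ref{Sec4} that kernel vectors of random matrices have no additive structure. Theorems \ref{thmA} and \ref{thmB} are proved in Section \ref{Sec5}, and Theorem \ref{thmC} in Section \ref{Sec6}.

\section{Preliminaries}

We use the following conventions.
\begin{itemize}
\item The letters $C,c$ denote positive constants which depend only on $\varepsilon,B,d,r$ and may change from line to line. We assume that $n$ is large in terms of these parameters.
\item $R:=\Z[y_1,\dots,y_d]$. A \textit{point} $\xi$ is a maximal ideal of $R$. Its residue field $k(\xi)$ is finite, and $f(\xi)$ is the image of $f\in R$ in $k(\xi)$. A point \textit{of} a prime ideal $\fp$ is one which contains $\fp$. We write $\dim\fp:=\dim R/\fp$.
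\item For $L\ge1$, let $R_L$ be the set of $f\in R$ of degree at most $L$ whose coefficients have absolute sum at most $2^L$. Then $R_LR_{L'}\subset R_{L+L'}$, and a sum of $s$ elements of $R_L$ lies in $R_{L+\log_2s}$.
\item Our hypotheses are invariant under transposition, so we take cokernels with respect to rows. For $M\in\M_n(R)$ and an $R$-module $\Gamma$, the homomorphisms $\cok(M)\to\Gamma$ are the vectors $V\in\Gamma^n$ with $MV=0$. The $i$-th row of $M$ is $M_i$.
\item For $V\in\Gamma^n$, let $\langle V\rangle$ be the additive group generated by its coordinates, and let $V_J$ be its restriction to a set of indices $J$.
\end{itemize}

\subsection{Random sums}

\begin{lemma}\label{fourier}
There is $0<\kappa\le1/4$, depending only on $\varepsilon$ and $B$, such that every admissible $a$ satisfies $|\EE e^{2\pi i\theta a}|\le1-2\kappa(1-\cos2\pi\theta)$ for all real $\theta$.
\end{lemma}

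\begin{proof}
Let $a'$ be an independent copy of $a$. For each prime $p$, some $b$ with $p\nmid b$ satisfies $\PP(a-a'=b)\ge\varepsilon/(4B)$. So $1$ is an integral combination of such integers $b$ with bounded coefficients. Hence one of them satisfies $\|b\theta\|\ge c\|\theta\|$, where $\|\cdot\|$ is the distance to $\Z$. It follows that $|\EE e^{2\pi i\theta a}|^2=\EE\cos2\pi\theta(a-a')\le1-c\|\theta\|^2$.
\end{proof}

Let $b_1,b_2,\dots$ be independent, with $\PP(b_j=1)=\PP(b_j=-1)=\kappa$ and $\PP(b_j=0)=1-2\kappa$. For a finite sequence $V$ in an abelian group, define
$$
\rho(V):=\PP\Big(\sum_jb_jV_j=0\Big)=\int\prod_j\big(1-2\kappa(1-\operatorname{Re}\theta(V_j))\big)\,d\theta,
$$
where $\theta$ runs over the characters of $\langle V\rangle$. All factors lie in $[0,1]$. Hence $\rho(V)\le\rho(V_J)$ for every $J$, and $0$ is the most likely value of $\sum b_jV_j$. By Lemma \ref{fourier} and Fourier inversion, independent admissible integers $X_j$ satisfy
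\begin{equation}\label{atom}
\max_a\PP\Big(\sum_jX_jV_j=a\Big)\le\rho(V).
\end{equation}

A sequence of length $m$ is \textit{dissociated} if its $2^m$ subsums are distinct. Let $\dim_+(V)$ be the largest length of a dissociated subsequence of $V$. Every term of $V$ is a combination of a maximal dissociated subsequence with coefficients in $\{0,\pm1\}$. We also have
\begin{equation}\label{diss}
\rho(V)\le(1-\kappa)^{\dim_+(V)}.
\end{equation}
Indeed, $b_j$ is a mixture in which the uniform distribution on $\{0,1\}$ has weight $2\kappa$. If this component is chosen for $s$ terms of a dissociated subsequence, then every value of the sum has conditional probability at most $2^{-s}$. Taking the mean of $2^{-s}$ gives (\ref{diss}).

\subsection{Lattices and moments}

\begin{lemma}\label{chain}
A set of vectors in $\Z^e$ of length at most $H\ge1$ has a subset of size at most $e(1+\log_2H)$ which generates the same group.
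\end{lemma}

\begin{proof}
By Hadamard's inequality, a maximal linearly independent subset generates a subgroup of index at most $H^e$. Adding a vector outside the current subgroup at least halves the index.
\end{proof}

We need the following special case of the theorem of Sawin and Wood on the moment problem.

\begin{theorem}\label{SW}
(\cite[Theorem 1.6 and Section 6]{SW22}) Let $R'$ be a finite commutative ring, and let $Y_n$ be random finite $R'$-modules. Suppose that $\EE(\#\Sur(Y_n,\Gamma))\to1$ for every finite $R'$-module $\Gamma$. Then for every finite $R'$-module $G$, the probability $\PP(Y_n\cong G)$ converges to a limit which depends only on $R'$ and $G$.
\end{theorem}

\section{A geometric sieve for bounded coefficients}\label{Sec3}

A polynomial $\phi\in K[z_1,\dots,z_r]$ is \textit{additive} if $\phi(z+z')=\phi(z)+\phi(z')$. In characteristic $0$ these are the linear forms. In characteristic $p$ they are the linear combinations of the monomials $z_i^{p^l}$. The goal of this section is the following theorem.

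\begin{theorem}\label{sieve}
Let $\fp\subset R$ be a prime ideal with $\dim\fp<r$. Let $V_0,\dots,V_\nu\in(R_D)^r$ with $D\ge\nu\ge2$, and let $m\ge(\log\nu)^2$ be an integer. Call a point $\xi$ of $\fp$ \textit{$m$-generic} if
$$
\dim_+\big(\phi(V_1(\xi)),\dots,\phi(V_\nu(\xi))\big)\ge m^3
$$
for every non-zero additive polynomial $\phi$ over $\overline{k(\xi)}$ of degree at most $2^m$. If $X_1,\dots,X_\nu$ are independent and admissible, then
$$
\PP\Big(V_0+\sum_{j=1}^\nu X_jV_j\text{ vanishes at some }m\text{-generic point}\Big)\le C(D\deg\fp)^Ce^{-cm}.
$$
\end{theorem}

\subsection{The degree of a prime ideal}

For an ideal $\fa$, let $h_\fa(L)$ be the binary logarithm of the size of the image of $R_L$ in $R/\fa$. For a prime $\fp$ of dimension $k$, define
$$
\deg\fp:=\sup_{L\ge1}h_\fp(L)/L^k\ \ge1.
$$
Counting polynomials gives $\deg(0)\le C$ and $\deg(pR)\le C\log p$. The ring $R/\fp$ contains a polynomial ring in $k$ of the variables $y_i$ over some $\F_p$, or in $k-1$ of them over $\Z$. Counting in this subring gives
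\begin{equation}\label{lower}
h_\fp(L)\ge cL^k\qquad(L\ge1).
\end{equation}
The next lemma is an elementary substitute for the arithmetic B\'ezout theorem.

\begin{lemma}\label{cut}
Let $\dim\fp=k$ and $f\in R_D\setminus\fp$. There are at most $CD\deg\fp$ minimal primes over $\fp+(f)$. Each has dimension $k-1$ and degree at most $CD\deg\fp$.
\end{lemma}

\begin{proof}
The statement on dimensions is the principal ideal theorem for finitely generated domains. Let $\fa=\fp+(f)$ and $s=\lceil L/D\rceil$. Let $g_0,\dots,g_{s-1}$ run over a set of representatives of $R_L$ modulo $\fa$. The sums $\sum_{i<s}f^ig_i$ lie in $R_{3L}$. They are distinct modulo $\fp$, because $f$ is not a zero divisor in $R/\fp$. Hence
$$
h_\fa(L)\le h_\fp(3L)/s\le3^kD(\deg\fp)L^{k-1}.
$$
This bounds the degrees of the minimal primes $\fq_1,\dots,\fq_a$ over $\fa$.

Choose $e_i\in\bigcap_{j\ne i}\fq_j\setminus\fq_i$. Considering the sums $\sum e_ig_i$ with $g_i\in R_L$, we get $h_\fa(2L)\ge\sum_ih_{\fq_i}(L)$ for large $L$. By (\ref{lower}), the right-hand side is at least $acL^{k-1}$, which bounds $a$.
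\end{proof}

We first treat independent equations. This is a version of the argument of \cite{NW22} in any dimension.

\begin{lemma}\label{indep}
Let $\dim\fp=k\le a$ and $0<\rho\le1$, and let $\Omega$ be a set of points of $\fp$. Let $f_1,\dots,f_a\in R_D$ be independent random polynomials with $\PP(f_i(\xi)=0)\le\rho$ for all $i$ and all $\xi\in\Omega$. Then they have a common zero in $\Omega$ with probability at most $C((a+1)D\deg\fp)^C\rho^{a-k}$.
\end{lemma}

\begin{proof}
Let $\xi\in\Omega$ be a common zero, and start with $\fq=\fp$. As long as some $f_i$ is not in $\fq$, replace $\fq$ by a minimal prime over $\fq+(f_i)$ which is contained in $\xi$. After at most $k$ steps, $\fq$ contains every $f_i$.

There are at most $(a+1)^k$ possible sequences of indices. Fix one and condition on the corresponding polynomials. By Lemma \ref{cut}, there are at most $C(D\deg\fp)^C$ possible final primes $\fq$. If $\fq$ has a point in $\Omega$, then the other polynomials all lie in $\fq$ with probability at most $\rho^{a-k}$.
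\end{proof}

\subsection{A degree reduction procedure}

Let $K$ be algebraically closed and $0<\rho<1$. A finitely supported random vector $U\in K^r$ is \textit{$\rho$-spread} if $\max_a\PP(\phi(U)=a)\le\rho$ for every non-zero additive polynomial $\phi$ of degree at most $1/\rho$. The proof of the next lemma follows a decoupling argument from the geometric Littlewood--Offord problem \cite{KS23,GK25}.

\begin{lemma}\label{hyper}
Let $U_1,\dots,U_r\in K^r$ be independent and $\rho$-spread. Let $P$ be a non-zero polynomial of degree at most $s$, where $1\le s\le1/\rho$. Then $\PP(P(U_1+\dots+U_r)=0)\le Cs^C\rho^c$.
\end{lemma}

\begin{proof}
First let $H\subset K^r$ be a subgroup which lies in a hypersurface of degree at most $s$. Let $\phi\ne0$ be a polynomial of least degree vanishing on $H$. We claim that $\phi$ is additive. For $h\in H$, the polynomial $\phi(z+h)-\phi(z)$ has smaller degree and vanishes on $H$, so it is zero. It follows that for any $a\in K^r$, the polynomial $\phi(z+a)-\phi(z)-\phi(a)$ vanishes on $H$. It also has smaller degree, so it is zero, which proves the claim. Consequently each $U_i$ lies in a given coset of $H$ with probability at most $\rho$.

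Now let $Y$ be an irreducible variety of dimension at most $j\le r-1$ and degree at most $\delta$, which lies in a hypersurface of degree at most $s$. We show by induction on $j$ that
$$
\PP(U_1+\dots+U_{j+1}\in Y)\le C\delta^C\rho^{2^{-j}}.
$$
The case $j=0$ is clear. Let $u,u'$ be independent copies of $U_{j+1}$. By the Cauchy--Schwarz inequality, the square of the probability is at most
$$
\PP\big(U_1+\dots+U_j\in(Y-u)\cap(Y-u')\big).
$$
The group $H=\{h:Y+h=Y\}$ lies in a translate of $Y$, so $\PP(u-u'\in H)\le\rho$. If $u-u'\notin H$, then the intersection has dimension at most $j-1$. By B\'ezout's inequality, it has at most $\delta^2$ components, each of degree at most $\delta^2$. This completes the induction. The lemma follows by taking for $Y$ the components of $\{P=0\}$.
\end{proof}

The following proposition is the main step. We split a random section as $U+W$. We then construct one polynomial, depending only on $U$, which vanishes at the zeros of $U+W$ for most $W$. This lowers the dimension by one.

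\begin{proposition}\label{reduce}
Let $\dim\fp=k<r$, and let $\Omega$ be a set of points of $\fp$. Let $F=F_0+U_1+\dots+U_{kr+1}$, where $F_0\in(R_D)^r$ is fixed and the $U_i\in(R_D)^r$ are independent. Suppose that $U_i(\xi)$ is $\rho$-spread over $\overline{k(\xi)}$ for all $i$ and all $\xi\in\Omega$. Then
$$
\PP(F\text{ has a zero in }\Omega)\le C(D\deg\fp)^C\rho^c.
$$
\end{proposition}

\begin{proof}
We may assume that $\Omega\neq\emptyset$, and we use induction on $k$. If $k=0$, then $\Omega=\{\fp\}$ and the probability is at most $\rho$. Let $k\ge1$ and $\delta:=\deg\fp$. Put $U=U_1+\dots+U_r$ and $W=F-U$. For each pair of values $(u,w)$ such that $u+w$ has a zero in $\Omega$, fix one such zero $\xi(u,w)$. Let $T\ge1$ be an integer, to be chosen later.

\medskip\noindent\textbf{Step 1.} \textit{An auxiliary polynomial.}
Let $W_1,\dots,W_T$ be independent copies of $W$. Let $s\ge1$ be an integer and $L=sD$. Consider the polynomials $P\in R[z_1,\dots,z_r]$ of degree less than $s$ in each variable, with coefficients in a fixed set of representatives of $R_L$ modulo $\fp$. By (\ref{lower}), there are at least $2^{cs^rL^k}$ of them. The values $P(-W_i)$ lie in $R_{CL}$, so the tuple $(P(-W_i))_{i\le T}$ takes at most $2^{T\delta(CL)^k}$ values modulo $\fp$.

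Take $s=\lceil(C'\delta T)^{1/r}\rceil$ with a large constant $C'$. Then two polynomials give the same tuple. Their difference, again denoted by $P$, is non-zero modulo $\fp$ and satisfies
$$
P(-W_i)\in\fp\qquad(1\le i\le T).
$$
For each value $u$ of $U$, put $Q_u:=P(u)$. Then $Q_u\in R_E$, where $E=CsD$.

\medskip\noindent\textbf{Step 2.} \textit{The polynomial $Q_u$ vanishes at most of the zeros.}
Fix $u$. For $Q\in R_E$, let $e_u(Q)$ be the probability over $W$ that $\xi(u,W)$ is defined and $Q$ does not vanish there. This depends only on $Q$ modulo $\fp$. If $\xi=\xi(u,W_i)$ is defined, then $u(\xi)=-W_i(\xi)$, so $Q_u(\xi)=0$. A union bound over the image of $R_E$ in $R/\fp$ therefore gives
$$
\PP\big(e_u(Q_u)>\tau\big)\le2^{\delta E^k}e^{-\tau T}\qquad(\tau>0),
$$
where the probability is over $W_1,\dots,W_T$. Hence the mean of $e_u(Q_u)$ is at most $2\delta E^k/T$. Averaging over $u$, we can fix $W_1,\dots,W_T$, and thus $P$, in such a way that
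\begin{equation}\label{step2}
\EE\, e_U(Q_U)\le\frac{2\delta E^k}T\le C(D\delta)^CT^{-1/r}.
\end{equation}
The last inequality uses $k\le r-1$.

\medskip\noindent\textbf{Step 3.} \textit{The polynomial $Q_U$ is rarely in $\fp$.}
Let $K$ be an algebraic closure of the fraction field of $R/\fp$. We claim that each $U_i$ is $\rho$-spread over $K$. Choose $\xi\in\Omega$. The map $R/\fp\to\overline{k(\xi)}$ extends to a valuation ring $\mathcal O$ of $K$. A non-zero additive polynomial $\phi$ over $K$ can be scaled so that its coefficients lie in $\mathcal O$ and one of them equals $1$. Its reduction $\overline\phi$ is then non-zero and additive, and $\phi(U_i)$ determines $\overline\phi(U_i(\xi))$. This proves the claim. By Lemma \ref{hyper},
\begin{equation}\label{step3}
\PP(Q_U\in\fp)\le Cs^C\rho^c.
\end{equation}
If $rs>1/\rho$, then the lemma does not apply, but (\ref{step3}) holds trivially.

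\medskip\noindent\textbf{Step 4.} \textit{Induction.}
Condition on $U=u$ with $Q_u\notin\fp$. A point of $\fp$ at which $Q_u$ vanishes is a point of a minimal prime $\fq$ over $\fp+(Q_u)$. By Lemma \ref{cut}, there are at most $CE\delta$ such primes, and each has dimension $k-1$ and degree at most $CE\delta$. Apply the induction hypothesis to each $\fq$, with the fixed vector $F_0+u$ and the remaining $(k-1)r+1$ summands. Together with (\ref{step2}) and (\ref{step3}), this gives
$$
\PP(F\text{ has a zero in }\Omega)\le C(D\delta)^C\big(T^{-1/r}+T^C\rho^c\big).
$$
The choice $T=\lceil\rho^{-c/(2C)}\rceil$ completes the proof.
\end{proof}

\subsection{Proof of Theorem \ref{sieve}}

We may assume that $m$ is large. Let $b=r\dim\fp+1$. Distribute the indices $1,\dots,\nu$ independently and uniformly into $b$ blocks. Fix an $m$-generic point $\xi$ and write $w^\phi=(\phi(V_j(\xi)))_{j\ge1}$. We claim that with probability at least $1/2$,
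\begin{equation}\label{blocks}
\dim_+(w^\phi_I)\ge m\quad\text{for every block }I\text{ and every additive }\phi\ne0\text{ of degree at most }2^m.
\end{equation}

For $|J|<m$, let $S(\phi,J)$ be the set of indices $j$ such that $w_j^\phi$ is a combination of $w^\phi_J$ with coefficients in $\{0,\pm1\}$. If (\ref{blocks}) fails, then some block is contained in some $S(\phi,J)$. The terms indexed by $S(\phi,J)$ have at most $(2\nu+1)^m$ distinct subsums. So a dissociated subsequence of them has length at most $m\log_2(2\nu+1)\le m^3/2$. Since $\xi$ is $m$-generic, at least $m^3/2$ indices lie outside $S(\phi,J)$. A given block avoids all of them with probability at most $e^{-m^3/(2b)}$.

It remains to count the sets $S(\phi,J)$. There are at most $\nu^m$ choices of $J$. The polynomials $\phi$ lie in a vector space of dimension at most $r(m+1)$. For fixed $J$, the set $S(\phi,J)$ is determined by which of at most $\nu3^m$ given linear forms vanish at $\phi$, and hence by a basis of the span of the vanishing forms. So the number of sets is at most
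$$
\nu^m(\nu3^m+1)^{r(m+1)}\le e^{Cm^2}.
$$
The claim follows from a union bound.

Now fix a partition, and let $\Omega$ be the set of points of $\fp$ which satisfy (\ref{blocks}). For $\xi\in\Omega$ and a block $I$, the sum $\sum_{j\in I}X_jV_j(\xi)$ is $(1-\kappa)^m$-spread by (\ref{atom}) and (\ref{diss}). By Proposition \ref{reduce}, there is a zero in $\Omega$ with probability at most $C(D\deg\fp)^Ce^{-cm}$. By the claim, the probability in the theorem is at most twice the mean of this probability over all partitions. \qed

\section{Kernel vectors of random matrices}\label{Sec4}

In this section $A\in\M_n(\Z)$ is admissible, $Z\in\M_n(R)$ is as in Theorem \ref{thmA}(1), and $M=A+Z$.

\subsection{Structured vectors}

We use a greedy argument in the style of the inverse Littlewood--Offord theorems of Tao and Vu \cite{TV09}. The idea of recovering a container from a few coordinates appears in \cite{CMMM21}.

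Let $\eta:=\kappa/100$. For a sequence $V\in\Gamma^n$ in an abelian group and a set of indices $J$, let $\pi_J$ be the distribution of $\sum_{j\in J}b_jV_j$. Put
$$
\rho_J:=\pi_J(0),\qquad S_J:=\{a\in\Gamma:\pi_J(a)\ge(1-\eta)\rho_J\}.
$$

\begin{definition}
The vector $V$ is \textit{structured} if there is a set $J$ with $|J|\le n^{1/3}/(2\kappa\eta)$ such that $V_j\in S_J$ for every $j\notin J$ and $|S_J|\rho_J\le1-\kappa$.
\end{definition}

\begin{lemma}\label{container}
If $\rho(V)\ge e^{-n^{1/3}}$ and $V$ is not structured, then $\langle V\rangle$ is finite and $\rho(V)\le(1+5\eta)/|\langle V\rangle|$.
\end{lemma}

\begin{proof}
For $j\notin J$ we have $\rho_{J\cup\{j\}}=(1-2\kappa)\rho_J+2\kappa\pi_J(V_j)$. Start with $J=\emptyset$, and add indices $j\notin J$ with $V_j\notin S_J$ for as long as possible. Each step multiplies $\rho_J$ by at most $1-2\kappa\eta$, and $\rho_J\ge\rho(V)$. So the process ends with $|J|\le n^{1/3}/(2\kappa\eta)$. Since $V$ is not structured, $S:=S_J$ satisfies $|S|\rho_J>1-\kappa$.

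The set $S$ is finite, symmetric and contains $0$. Let $kS$ denote its $k$-fold sumset. We have $\widehat\pi_J\ge0$ and
$$
\rho_J-\pi_J(a)=\frac12\int\widehat\pi_J(\theta)\,|1-\theta(a)|^2\,d\theta.
$$
The triangle inequality in $L^2$ gives $\pi_J(a)\ge(1-k^2\eta)\rho_J$ for $a\in kS$.

Suppose that $a\in3S\setminus2S$. Then $S$ and $a+S$ are disjoint subsets of $4S$, so $2|S|(1-16\eta)\rho_J\le1$, a contradiction. Hence $H:=2S$ is a subgroup, and
$$
|H|(1-4\eta)\rho_J\le\pi_J(H).
$$
If $V_j\notin H$ for some $j\in J$, then passing to $\Gamma/H$ gives $\pi_J(H)\le1-2\kappa$. This again contradicts $|S|\rho_J>1-\kappa$. Therefore $H=\langle V\rangle$, and the lemma follows.
\end{proof}

\begin{proposition}\label{nostructure}
With probability at least $1-e^{-cn}$, there is no $R$-module $\Gamma$ with a structured vector $V\in\Gamma^n$ such that $MV=0$.
\end{proposition}

\begin{proof}
We attach to a structured vector $V$ a \textit{type} $(J,\Lambda,\Phi)$. The set $J$ is as in the definition. The group $\Lambda\subset\Z^J$ is generated by the relations of $V_J$ with coefficients in $[-2,2]$. By Lemma \ref{chain}, there are $\exp(O(n^{2/3}\log n))$ possible pairs $(J,\Lambda)$.

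The group $\Lambda$ tells us which vectors in $\{0,\pm1\}^J$ give the same combination of $V_J$. So it determines $\rho_J$, together with a list of $|S_J|$ such vectors which represent the elements of $S_J$. We can therefore write $V=\Phi V_J$, where the $j$-th row of the integral matrix $\Phi$ is the $j$-th unit vector if $j\in J$, and is taken from the list otherwise. There are at most $|S_J|^n$ choices of $\Phi$.

Fix a type. The vectors $M_i\Phi\in R^J$ have entries of degree at most $B$. So they can be viewed as vectors in $\Z^{O(|J|)}$ of length at most $n^C$. By Lemma \ref{chain}, there is a set $I$ of at most $n_0:=Cn^{1/3}\log n$ rows such that every $M_i\Phi$ is an integral combination of those with $i\in I$.

Fix $I$ and condition on these rows. If some vector of the given type is annihilated by them, choose one such vector $V'$. If $I$ has the property above, then all other rows also annihilate $V'$. By (\ref{atom}), this has probability at most $\rho_J^{\,n-n_0}$.

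There are $e^{o(n)}$ choices of $I$, and $\rho_J^{-n_0}\le2^{|J|n_0}=e^{o(n)}$. Summing over all types gives the bound $e^{o(n)}(1-\kappa)^n$.
\end{proof}

Let $\calG$ be the event that the conclusion of Proposition \ref{nostructure} holds for both $M$ and its transpose. Set
$$
m_0:=\lceil n^{1/100}\rceil,\qquad N_0:=\exp(n^{1/25}),\qquad m_1:=\lceil n^{1/20}\rceil,\qquad N_1:=\exp(n^{3/10}).
$$

\begin{lemma}\label{kernel}
On the event $\calG$, the following hold for $M$, and likewise for its transpose.
\begin{enumerate}
\item Let $\xi$ be a point of characteristic $p>N_0$. Every non-zero vector $w$ over $\overline{k(\xi)}$ with $M(\xi)w=0$ satisfies $\dim_+(w)\ge m_0^3$.
\item Suppose that $R=\Z[t]$ and $M=A-tI_n$. Let $0\ne w\in\overline{\F}_p^{\,n}$, let $g$ be the monic polynomial of least degree with $g(A)w=0$, and put $\ell=\deg g$.
\begin{enumerate}
\item If $p>N_0$ and $\ell\le4$, then $\dim_+(w)\ge m_0^3$.
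\item If $g$ has a root $\lambda$ with $|\F_p(\lambda)|>N_1$ and $\ell\le2m_1+2$, then $\dim_+(w)\ge m_1^3$.
\end{enumerate}
\end{enumerate}
\end{lemma}

\begin{proof}
Let $e=\dim_+(w)$.

(1) The sum $\sum b_jw_j$ takes at most $(2n+1)^e$ values, so $\rho(w)\ge(2n+1)^{-e}$. If $e<m_0^3$, then Lemma \ref{container} gives $p\le|\langle w\rangle|\le2(2n+1)^e<N_0$, a contradiction.

(2) Put $V_j=(w_j,(Aw)_j,\dots,(A^{\ell-1}w)_j)\in\overline{\F}_p^{\,\ell}$. Letting $t$ act by the companion matrix of $g$, we have $AV=tV$. Each coordinate of $A^iw$ is a combination of $e$ fixed elements with integral coefficients bounded by $(Bn)^i$. Hence $\rho(V)\ge(3Bn)^{-\ell^2e}$. If (a) or (b) fails, then this is at least $e^{-n^{1/3}}$, and Lemma \ref{container} gives
$$
|\langle V\rangle|\le2(3Bn)^{\ell^2e}.
$$
The right-hand side is less than $N_0$ in case (a), and less than $N_1$ in case (b). On the other hand, the $\F_p$-space $\langle V\rangle$ is stable under $t$, and it spans $\overline{\F}_p^{\,\ell}$ by the minimality of $g$. So every root $\lambda$ of $g$ is an eigenvalue of $t$ on $\langle V\rangle$. This gives $|\F_p(\lambda)|\le|\langle V\rangle|$, a contradiction.
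\end{proof}

\subsection{Moments}

\begin{proposition}\label{moments}
Let $\Gamma$ be an abelian group of order at most $\exp(n^{1/3})$, and let $\psi:\Gamma^n\to\Gamma^n$ be any map. Then
$$
\sum_{\langle V\rangle=\Gamma}\rho(V)^n=1+O(e^{-cn})\qquad\text{and}\qquad\sum_{\langle V\rangle=\Gamma}\PP(AV=\psi(V))=1+O(e^{-cn}).
$$
\end{proposition}

\begin{proof}
By (\ref{atom}), each term of the second sum is at most the corresponding term of the first. For structured $V$, there are $e^{o(n)}$ choices of $(J,V_J)$ and at most $|S_J|^n$ choices of the other coordinates. So these vectors contribute at most $e^{o(n)}(1-\kappa)^n$. Since $\rho(V)\ge1/|\Gamma|$, Lemma \ref{container} gives $\rho(V)\le(1+5\eta)/|\Gamma|$ for all other $V$ in the sum.

Let $\mathcal V$ be the set of $V\in\Gamma^n$ such that $\sum_j\operatorname{Re}\theta(V_j)\ge n/2$ for some character $\theta\ne1$. Hoeffding's inequality gives $|\mathcal V|\le|\Gamma|^{n+1}e^{-n/8}$. So the vectors in $\mathcal V$ which are not structured contribute at most $|\Gamma|e^{5\eta n-n/8}$.

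Every $V\notin\mathcal V$ generates $\Gamma$. For such $V$, Fourier inversion shows that $\rho(V)$ and all the probabilities $\PP(A_iV=a)$ equal $|\Gamma|^{-1}+O(e^{-\kappa n})$. These vectors contribute $1+O(e^{-cn})$ to each sum.
\end{proof}

If $AV=tV$, then $\langle V\rangle$ is a $\Z[t]$-module. Hence every $\Z[t]$-module $\Gamma$ of order at most $\exp(n^{1/3})$ satisfies
\begin{equation}\label{sur}
\EE\big(\#\Sur(\cok(A-tI_n),\Gamma)\big)=1+O(e^{-cn}).
\end{equation}
In particular, $\Gamma$ is a quotient of $\cok(A-tI_n)$ with probability at most $2/|\Aut(\Gamma)|$.

\section{Proofs of Theorems \ref{thmA} and \ref{thmB}}\label{Sec5}

We keep the notation of Section \ref{Sec4}, and consider two settings.
\begin{itemize}
\item[(I)] $\fp=(0)$, $m=m_0$, and $\Omega$ is the set of points of characteristic greater than $N_0$.
\item[(II)] $R=\Z[t]$, $M=A-tI_n$, $\fp=(p)$ for a prime $p\le N_0$, $m=m_1$, and $\Omega$ is the set of points $\xi$ of $\fp$ with $|k(\xi)|>N_1$.
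\end{itemize}
In both settings $\deg\fp\le Cn$. All minors used below, and their first two derivatives, lie in $R_D$ for $D=n^2$.

\subsection{Coranks at large points}

\begin{proposition}\label{zeros}
Let $k=\dim\fp$. In either setting, the probability that $\calG$ holds and some $M(\xi)$ with $\xi\in\Omega$ has a non-zero left or right kernel vector with at least $k$ zero coordinates is at most $e^{-cm}$.
\end{proposition}

\begin{proof}
It suffices to treat right kernel vectors. Choose such a vector $w$ with minimal support, and let $a\ge k$ be the number of its zero coordinates. The columns of $M(\xi)$ in the support of $w$ have rank $n-a-1$. Choose a set $I$ of $n-a-1$ rows on which they have this rank. Cramer's rule gives a vector $u\in(R_D)^n$, depending only on the support and on the rows in $I$, such that $u(\xi)$ is a non-zero multiple of $w$. On $\calG$ we have $\dim_+(u(\xi))\ge m$ by Lemma \ref{kernel}.

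Fix the support and $I$, and condition on the rows in $I$. Apply Lemma \ref{indep} to the $a+1$ independent polynomials $M_iu$ with $i\notin I$, and to the set of points of $\fp$ where $\dim_+(u(\xi))\ge m$. By (\ref{atom}) and (\ref{diss}), we can take $\rho=(1-\kappa)^m$. The total probability is at most
$$
\sum_{a=k}^{n-1}n^{2a+1}\cdot n^C\rho^{a+1-k}\le e^{-cm}.\qedhere
$$
\end{proof}

\begin{proposition}\label{corank}
Suppose that $r^2\ge d+2$. In setting (I), the probability that $\calG$ holds and some $M(\xi)$ with $\xi\in\Omega$ has corank at least $r$ is at most $e^{-cm_0}$.
\end{proposition}

\begin{proof}
A kernel of dimension $e$ contains a non-zero vector with $e-1$ zero coordinates. By Proposition \ref{zeros}, we may therefore assume that the corank $e$ satisfies $r\le e\le d+1$. Choose a minor of order $n-e$ which is non-zero at $\xi$, and let $I$ be its set of rows. There are at most $n^C$ choices of $e$ and of the minor. Cramer's rule gives $u_1,\dots,u_e\in(R_D)^n$, depending only on these choices and on the rows in $I$, whose values at $\xi$ form a basis of the kernel of $M(\xi)$.

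Condition on the rows in $I$. The vector
$$
F=(M_iu_l)_{i\notin I,\,1\le l\le e}\in R^{e^2}
$$
is an affine function of the $en$ remaining entries of $A$, and $F(\xi)=0$. Since $e^2>d+1=\dim\fp$, Theorem \ref{sieve} applies to $F$. It remains to check that $\xi$ is $m_0$-generic when $\calG$ holds.

The characteristic of $\xi$ exceeds $2^{m_0}$, so we only need to consider non-zero linear forms $\phi=(\phi_{il})$. The coefficients of the entries of the $i$-th row in $\phi(F(\xi))$ form the vector $\sum_l\phi_{il}u_l(\xi)$. For some $i$ this is a non-zero kernel vector of $M(\xi)$. Lemma \ref{kernel}(1) completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmA}]
(1) The primes $p>N_0$ are covered by Propositions \ref{nostructure} and \ref{corank}. Let $p\le N_0$ and $x\in\F_p^d$. Apply Proposition \ref{moments} with $\Gamma=\F_p^r$ and $\psi(V)=-Z(x)V$. It shows that $M(x)$ has corank at least $r$ with probability at most $2/|\GL_r(\F_p)|$. The sum over $x$ and over $p>N$ is at most $C\sum_{p>N}p^{d-r^2}\le C/N$.

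(2) Let $M=A^{(0)}+\sum_{l\ge1}y_lA^{(l)}$, and let $\Gamma$ be a fixed finite $R$-module. We claim that $\EE(\#\Sur(\cok(M),\Gamma))\to1$. Conditioning on $A^{(1)},\dots,A^{(d)}$ and using Proposition \ref{moments}, we see that the vectors $V$ with $\langle V\rangle=\Gamma$ contribute $1+o(1)$.

Suppose that $V$ generates $\Gamma$ as an $R$-module, but $H=\langle V\rangle\ne\Gamma$. Then $y_lV_j\notin H$ for some $l$ and $j$. The equation $M_iV=0$ requires $\sum_{l\ge1}y_lA_i^{(l)}V\in H$, which has probability at most $1-2\kappa$. Given $A^{(1)},\dots,A^{(d)}$, the equation holds with probability at most $\rho(V)$. By Proposition \ref{moments} applied to $H$, each $H\neq\Gamma$ contributes at most $2(1-2\kappa)^n$. This proves the claim.

Now consider the quotient $R'=\prod_{p\le N}\prod_{x\in\F_p^d}\F_p$ of $R$. A family of independent uniform matrices over the factors of $R'$ also has cokernel moments tending to $1$. By Theorem \ref{SW}, the probability that $M(x)$ has corank less than $r$ for all $p\le N$ and $x\in\F_p^d$ converges to $\prod_{p\le N}\beta_r(p)^{p^d}$.

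Since $1-\beta_r(p)\asymp p^{-r^2}$, the infinite product is positive exactly when $r^2\ge d+2$. If it is zero, we conclude by letting $N\to\infty$. Otherwise we also use part (1), after conditioning on $A^{(1)},\dots,A^{(d)}$.
\end{proof}

\subsection{Repeated eigenvalues}

From now on $M=A-tI_n$ and $f(t)=\det M$. Fix a row $i$, and let $u(t)$ be the $i$-th column of the adjugate of $M$. It does not depend on the $i$-th row of $A$, and
\begin{equation}\label{linear}
Mu(t)=f(t)e_i,\qquad f(t)=\sum_jA_{ij}u_j(t)-tu_i(t),
\end{equation}
where $e_i$ is the $i$-th unit vector. Let $\lambda\in\overline{\F}_p$ be a root of $f$ of multiplicity greater than $j$. Differentiating the first identity gives
\begin{equation}\label{jordan}
(A-\lambda I_n)u(\lambda)=0,\qquad(A-\lambda I_n)u^{(l)}(\lambda)=l\,u^{(l-1)}(\lambda)\quad(1\le l\le j).
\end{equation}
Moreover, $u(\lambda)\ne0$ unless some left eigenvector for $\lambda$ has $i$-th coordinate zero. If $u(\lambda)\neq0$ and $j<p$, then (\ref{jordan}) shows that $u(\lambda),\dots,u^{(j)}(\lambda)$ form a basis of an $A$-stable subspace of the generalized $\lambda$-eigenspace.

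\begin{proof}[Proof of Theorem \ref{thmB}]
We may assume that $\calG$ holds. There are three cases.

\medskip\noindent\textbf{Case 1.} \textit{An exceptional prime $p>N_0$.}

By Proposition \ref{corank} with $(d,r)=(1,2)$, we may assume that all eigenspaces over $\overline{\F}_p$ have dimension $1$. By Proposition \ref{zeros}, we may assume that every left eigenvector has at most one zero coordinate. Since $p$ is exceptional, $f$ has two distinct repeated roots $\lambda,\mu$, or a root $\lambda$ of multiplicity at least $3$. Choose a row $i$ such that $u$ is non-zero at these roots. We take a union bound over $i$, and condition on the other rows.

In the first situation, consider
$$
F=(f(y_1),f'(y_1),f(y_2),f'(y_2))\in\Z[y_1,y_2]^4.
$$
By (\ref{linear}), it is an affine function of the $i$-th row of $A$. It vanishes at the point $\xi$ defined by $(\lambda,\mu)$. Applying a non-zero linear form to the coefficients of this affine function at $\xi$ gives a non-trivial combination $w$ of $u(\lambda),u'(\lambda),u(\mu),u'(\mu)$. These vectors form a basis of an $A$-stable subspace. So $w\ne0$, and Lemma \ref{kernel}(2a) gives $\dim_+(w)\ge m_0^3$. As $p>2^{m_0}$, the point $\xi$ is $m_0$-generic. There are four equations on a ring of dimension three, so Theorem \ref{sieve} bounds the probability by $n^Ce^{-cm_0}$.

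In the second situation, apply the same argument to $(f,f',f'')\in\Z[t]^3$. There are three equations on a ring of dimension two.

\medskip\noindent\textbf{Case 2.} \textit{A prime $p\le N_0$ and a repeated eigenvalue $\lambda$ with $|\F_p(\lambda)|>N_1$.}

Fix $p$ and work in setting (II). By Proposition \ref{zeros}, we may assume that left eigenvectors for $\lambda$ have no zero coordinate. Take $i=n$, so that $u(\lambda)\ne0$, and condition on the other rows. We apply Theorem \ref{sieve} to $F=(f,f')$ and the prime $\fp=(p)$, which has dimension one.

Applying a non-zero additive polynomial of degree at most $2^{m_1}$ to the coefficients of $F$ at $\lambda$ gives a non-trivial combination $w$ of the vectors
$$
u(\lambda^{p^l}),\quad u'(\lambda^{p^l})\qquad(0\le l\le m_1).
$$
The degree of $\lambda$ over $\F_p$ is at least $\log N_1/\log N_0>m_1$. So the conjugates $\lambda^{p^l}$ are distinct, and these vectors form a basis of an $A$-stable subspace of dimension $2m_1+2$. Hence $w\ne0$, and Lemma \ref{kernel}(2b) shows that the point defined by $\lambda$ is $m_1$-generic. The total probability over all $p\le N_0$ is at most $N_0n^Ce^{-cm_1}\le e^{-cm_1/2}$.

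\medskip\noindent\textbf{Case 3.} \textit{A prime $p\le N_0$ and repeated eigenvalues in fields of size at most $N_1$.}

Let $g\in\F_p[t]$ be monic and irreducible, with $q=p^{\deg g}\le N_1$. If $g^2\mid f$, then $\cok(M)$ surjects onto $\F_p[t]/(g^2)$ or onto $(\F_p[t]/(g))^2$. By (\ref{sur}), this has probability at most $Cq^{-2}$. There are at most $q$ such polynomials for each $q$. So those with $q>N$ contribute $O(1/N)$. Together with Case 2, this proves part (2).

Similarly, the polynomials of degree at least $2$ contribute $O(p^{-2})$. Suppose finally that $p$ is exceptional and all repeated eigenvalues lie in $\F_p$. Then $\cok(M)$ surjects onto one of
$$
(\F_p[t]/(t-x))^2,\qquad\F_p[t]/((t-x)^3),\qquad\F_p[t]/((t-x)^2(t-x')^2)\qquad(x\ne x'\in\F_p).
$$
By (\ref{sur}), this has probability $O(p\cdot p^{-4}+p\cdot p^{-3}+p^2\cdot p^{-4})=O(p^{-2})$. Summing over $N<p\le N_0$ and adding Cases 1 and 2 proves part (1).
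\end{proof}

\section{Joint distribution at all primes}\label{Sec6}

\subsection{Local distributions}

Let $\fm=(p,g)$ be a maximal ideal of $\Z[t]$, with residue field of size $q$. A \textit{lattice at $\fm$} is a $\Z_p[t]$-module $L$, free of finite rank over $\Z_p$, such that the characteristic polynomial $\chi_L$ of $t$ is a power of $g$ modulo $p$. It is a module over the completion $\widehat R$ of $\Z[t]$ at $\fm$. Write $K_L:=\Q_p[t]/(\chi_L)$, and let $\Fit_i(L)\subset\widehat R$ be the Fitting ideals of $L$.

The completion $L_\fm(A)$ of $\cok(A-tI_n)$ is a lattice at $\fm$. We have
$$
\Fit_i(L_\fm(A))=J_i(A)\widehat R\quad(i\ge1),\qquad K_A\otimes\Q_p=\prod_{\fm\ni p}K_{L_\fm(A)}.
$$

Define independent random lattices $\calL_\fm$ as follows. Choose a finite $g$-primary $\F_p[t]$-module $G$ with probability $c_\infty(q)/|\Aut(G)|$. Represent $t$ on $G$ by a matrix over $\F_p$, and let $t$ act on $\calL_\fm$ by a Haar random lift of this matrix to $\Z_p$. The characteristic polynomial of $\calL_\fm$ is almost surely separable. We define $\sigma_p$ to be the probability that the discriminant exponents of the algebras $K_{\calL_\fm}$, over all $\fm\ni p$, have sum at most $1$.

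The next two lemmas are local, and closely related statements appear in \cite{CY23,She26}.

\begin{lemma}\label{local}
Let $A_n$ be admissible, let $\Sigma$ be a finite set of maximal ideals, and let $l\ge1$. Then $(L_\fm(A_n)/\fm^l)_{\fm\in\Sigma}$ converges in distribution to $(\calL_\fm/\fm^l)_{\fm\in\Sigma}$.
\end{lemma}

\begin{proof}
By (\ref{sur}), the moments over the finite ring $\prod_{\fm\in\Sigma}\Z[t]/\fm^l$ tend to $1$. The same holds for a Haar random matrix over $\prod_p\Z_p$, since there $\PP(AV=tV)=|\Gamma|^{-n}$ whenever $\langle V\rangle=\Gamma$. By Theorem \ref{SW}, it suffices to treat the Haar model.

By the cycle index for matrices over a finite field \cite{Sto88,Ful02}, finitely many primary parts of a uniform matrix over $\F_p$ converge to independent modules with the distributions $c_\infty(q)/|\Aut(G)|$. Condition on $A$ modulo $p$. After a conjugation, we may assume that this reduction is block diagonal, with the primary parts as blocks.

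Consider the map $(Y,A')\mapsto(I+pY)A'(I+pY)^{-1}$, where $A'$ is a block diagonal lift and $Y$ has zero diagonal blocks. The blocks have coprime characteristic polynomials modulo $p$. So by Hensel's lemma, this map is a measure-preserving bijection onto the set of all lifts. Hence the lattices $L_\fm(A)$ are given by independent Haar random lifts of the blocks.
\end{proof}

\begin{lemma}\label{determine}
Let $L$ be a lattice at $\fm$ such that $\chi_L$ is separable. Then there is $l$ with the following property. Every lattice $L'$ at $\fm$ with $L'/\fm^l\cong L/\fm^l$ satisfies $K_{L'}\cong K_L$ and $\Fit_i(L')=\Fit_i(L)$ for all $i\ge1$.
\end{lemma}

\begin{proof}
The Fitting ideals of $L$ and $L'$ agree modulo $\fm^l$. By Nakayama's lemma, if $\fm^l\subset\fm I$ and $I'+\fm^l=I+\fm^l$, then $I'=I$. The ideal $\Fit_1(L)$ contains $\chi_L$ and its derivative, so it is open. This proves the statement on Fitting ideals.

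Fix $j\ge1$ and apply the same remark to $I=\Fit_0(L)+(p^j)=(\chi_L,p^j)$. For large $l$ we get $(\chi_{L'},p^j)=I$. The characteristic polynomial of $t$ on $\widehat R/I$ over $\Z/p^j\Z$ is $\chi_L$, so $\chi_{L'}\equiv\chi_L\bmod p^j$. If $j$ is large, then Krasner's lemma gives $K_{L'}\cong K_L$.
\end{proof}

\subsection{Proof of Theorem \ref{thmC}}

Let $N\ge2$, and let $\Sigma_N$ be the set of maximal ideals with $p\le N$ and $q\le N^2$. By Lemmas \ref{local} and \ref{determine}, the algebras $K_{L_\fm(A_n)}$ and the ideals $\Fit_i(L_\fm(A_n))$, for $\fm\in\Sigma_N$ and $i\ge1$, converge jointly in total variation to those of the lattices $\calL_\fm$.

By Theorem \ref{thmB}, the following two properties hold with probability $1-O(1/N)-o(1)$.
\begin{itemize}
\item No prime $p>N$ is exceptional.
\item For $p\le N$, every repeated irreducible factor of $\chi_{A_n}$ modulo $p$ defines an ideal in $\Sigma_N$.
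\end{itemize}
We may also assume that the characteristic polynomials at the ideals in $\Sigma_N$ are separable. Then $\chi_{A_n}$ is separable, as one sees over $\Q_2$.

On this event, $L_\fm(A_n)$ is a cyclic module for $\fm\notin\Sigma_N$, so no $J_i(A_n)$ is contained in such an $\fm$. If $p\le N$ and $\fm\notin\Sigma_N$, then $K_{L_\fm(A_n)}$ is unramified. If $p>N$, then by Hensel's lemma $K_{A_n}\otimes\Q_p$ is the product of an unramified algebra and at most one quadratic algebra. Since $p$ is odd, $p^2\nmid\Delta(A_n)$.

Therefore, outside an event of probability $O(1/N)+o(1)$, the pair in the theorem is a fixed function of the local data at $\Sigma_N$. Its distributions thus form a Cauchy sequence in total variation. The limit is obtained from the lattices $\calL_\fm$ by letting $N\to\infty$, so it is universal. It remains to compute the three probabilities.

The lattice $\calL_\fm$ is a cyclic module with probability
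$$
c_\infty(q)\Big(1+\sum_{l\ge1}\frac1{q^l-q^{l-1}}\Big)=\beta_2(q)=(1-q^{-6})\prod_{i\ge4}(1-q^{-i}).
$$
The event in (1) says that $L_\fm(A_n)$ is cyclic for every $\fm=(p,t+x)$. There are $p$ such ideals above each prime $p$, which proves (1). The event in (2) says that $L_\fm(A_n)$ is cyclic for every $\fm$. So (2) follows from $\prod_\fm(1-q^{-s})=\zeta(s-1)^{-1}$.

The limit in (3) is $\prod_p\sigma_p$ by independence. For fixed $p$, the probability that $\calL_\fm/p$ has length at most $1$ for every $\fm\ni p$ is
$$
\prod_{\fm\ni p}c_\infty(q)\frac q{q-1}=\prod_{i\ge2}\prod_{\fm\ni p}(1-q^{-i})=c_\infty(p).
$$
On this event all the algebras are unramified, so $\sigma_p\ge c_\infty(p)$.

If $p$ is odd, we may also allow length $2$ at exactly one of the $p$ ideals with $q=p$. There are $p^2$ nilpotent $2\times2$ matrices over $\F_p$, so the sum of $1/|\Aut(G)|$ over the modules of length $2$ is $p^2/|\GL_2(\F_p)|$. This adds the probability
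$$
c_\infty(p)\cdot p\cdot\frac{p^2}{|\GL_2(\F_p)|}\cdot\frac{p-1}p=c_\infty(p)\frac p{p^2-1}.
$$
The resulting lower bounds for $\sigma_p$ are $1-O(p^{-2})$, and their product is $0.184\ldots$. \qed

{\small
\begin{thebibliography}{99}
\bibitem{CMMM21} M. Campos, L. Mattos, R. Morris and N. Morrison, On the singularity of random symmetric matrices, Duke Math. J. 170 (2021).
\bibitem{CH21} G. Cheong and Y. Huang, Cohen--Lenstra distributions via random matrices over complete discrete valuation rings with finite residue fields, Illinois J. Math. 65 (2021).
\bibitem{CY23} G. Cheong and M. Yu, The distribution of the cokernel of a polynomial evaluated at a random integral matrix, arXiv:2303.09125.
\bibitem{Ebe22} S. Eberhard, The characteristic polynomial of a random matrix, Combinatorica 42 (2022).
\bibitem{Eke91} T. Ekedahl, An infinite version of the Chinese remainder theorem, Comment. Math. Univ. St. Paul. 40 (1991).
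\bibitem{FW89} E. Friedman and L. C. Washington, On the distribution of divisor class groups of curves over a finite field, in Th\'eorie des nombres (Quebec, 1987), de Gruyter, 1989.
\bibitem{Ful02} J. Fulman, Random matrix theory over finite fields, Bull. Amer. Math. Soc. 39 (2002).
\bibitem{GK25} A. Grebennikov and M. Kwan, Geometric Littlewood--Offord problems via lattice point counting, arXiv:2505.24699.
\bibitem{GK10} L. Guth and N. H. Katz, Algebraic methods in discrete analogs of the Kakeya problem, Adv. Math. 225 (2010).
\bibitem{JL23} J. Jung and J. Lee, Joint distribution of the cokernels of random $p$-adic matrices II, arXiv preprint, 2023.
\bibitem{Kon95} T. Kondo, Algebraic number fields with the discriminant equal to that of a quadratic number field, J. Math. Soc. Japan 47 (1995).
\bibitem{KS23} M. Kwan and L. Sauermann, Resolution of the quadratic Littlewood--Offord problem, arXiv:2312.13826.
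\bibitem{Lee23} J. Lee, Joint distribution of the cokernels of random $p$-adic matrices, Forum Math. 35 (2023).
\bibitem{Lvo26} N. Lvov, Universality results for random matrices over finite local rings, arXiv:2601.10821.
\bibitem{LVW26} N. Lvov and A. Van Werde, On the satisfaction frequency of spectral characterization conditions, arXiv:2603.26932.
\bibitem{NW22} H. H. Nguyen and M. M. Wood, Random integral matrices: universality of surjectivity and the cokernel, Invent. Math. 228 (2022).
\bibitem{NW25} H. H. Nguyen and M. M. Wood, Local and global universality of random matrix cokernels, arXiv:2210.08526.
\bibitem{Poo03} B. Poonen, Squarefree values of multivariable polynomials, Duke Math. J. 118 (2003).
\bibitem{SW22} W. Sawin and M. M. Wood, The moment problem for random objects in a category, arXiv:2210.06279.
\bibitem{She26} J. Shen, The resultant distribution method: universality for $p$-adic random matrices and polynomials, arXiv:2608.06576.
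\bibitem{Sto88} R. Stong, Some asymptotic results on finite vector spaces, Adv. in Appl. Math. 9 (1988).
\bibitem{TV09} T. Tao and V. Vu, Inverse Littlewood--Offord theorems and the condition number of random discrete matrices, Ann. of Math. 169 (2009).
\bibitem{Woo19} M. M. Wood, Random integral matrices and the Cohen--Lenstra heuristics, Amer. J. Math. 141 (2019).
\bibitem{Xia26} Z. Xiang, Almost all graphs are determined by their generalized spectrum, arXiv:2610.11047.
\end{thebibliography}
}

\end{document}
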